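\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\allowdisplaybreaks

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\diag{\operatorname{diag}}
\def\UOT{U_{\Omega T}}
\def\Mt{\widetilde M}
\def\gt{\tilde g}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}

\begin{document}

\title{\bf Extremal Singular Values and Rigidity for Restrictions of Unitary Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the extremal singular values of a random restriction of an $n\times n$ unitary matrix converge to the edges of the limiting distribution whenever the entries are $o(1/\log n)$, and that this condition is sharp. For discrete Fourier transform (DFT) matrices and all other complex Hadamard matrices we also prove rigidity on the optimal scale, away from hard edges, and we determine the limiting law of the extremal singular values at soft edges.
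\end{abstract}

\section{Introduction}

A Hermitian matrix with eigenvalues $\lambda_1,\dots,\lambda_n$ has the empirical distribution $\frac1n\sum_j\delta_{\lambda_j}$. For the classical random matrices this distribution was understood in three stages. Wigner \cite{Wig55} and Mar\v cenko and Pastur \cite{MP67} found its limit. The extremal eigenvalues were later shown to converge to the edges of the limiting support \cite{Gem80,BY88,BY93}. Finally, each eigenvalue was shown to lie within $n^\eps$ spacings of its predicted position, a property called \emph{rigidity} \cite{EYY12}.

This paper carries out the second and third stages for restrictions of a deterministic $n\times n$ unitary matrix $U$. Keep each row with probability $\alpha=1-q$ and each column with probability $\beta=1-p$, all independently. Call the sets of kept indices $\Omega$ and $T$, and the resulting matrix $\UOT$. For DFT and Haar matrices, Farrell \cite{Far10} showed that the empirical distribution of the $\min(|\Omega|,|T|)$ largest eigenvalues of $\UOT\UOT^*$ converges to Wachter's law \cite{Wac80}
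\[
f_{p,q}=\frac{\nu+(\alpha+\beta-1)_+\,\delta_1}{\min(\alpha,\beta)},\qquad
d\nu=\frac{\sqrt{(r_+-\lambda)(\lambda-r_-)}}{2\pi\lambda(1-\lambda)}\,1_{[r_-,r_+]}(\lambda)\,d\lambda,
\]
where
\[
r_\pm=\Big(\sqrt{\alpha(1-\beta)}\pm\sqrt{\beta(1-\alpha)}\Big)^2 .
\]
He conjectured that the extremal eigenvalues converge to the edges of the support.

We prove this conjecture for all $p,q\in(0,1)$ and for every $U$ whose entries are $o(1/\log n)$. The conclusion can fail when the entries are $O(1/\log n)$. When $U$ is a complex Hadamard matrix, meaning that $|U_{jk}|=n^{-1/2}$ for all $j,k$, we prove much more. Evaluate $\nu$ and $r_\pm$ at the realized densities $|\Omega|/n$ and $|T|/n$. If $p\ne q$ and $p+q\neq1$, then the number of eigenvalues in every interval agrees with Wachter's law up to an error $n^\eps$, and the extremal nontrivial eigenvalues are within $n^{-2/3+\eps}$ of $r_\pm$. It follows that their fluctuations are Gaussian and of order $n^{-1/2}$. The formal statements are Theorems~\ref{edge} and~\ref{rigid} and Corollary~\ref{clt}. The two theorems also cover random subsets of deterministic equiangular tight frames.

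The limiting distribution has been extended in several directions. Asymptotic freeness for Fourier and Hadamard conjugations is proved in \cite{TCSV10,AF14}. Haikin, Zamir and Gavish \cite{HZG17} observed Wachter's law numerically for many deterministic frames. It was proved for a class of equiangular frames in \cite{MMP21}, and for incoherent tight frames by Kunisky \cite{Kun23}. Edge fluctuations are known in the Haar case \cite{Col05,Joh08}, and a local law is known for MANOVA matrices built from independent entries \cite{EF13}. These models contain of order $n^2$ independent variables, while ours contains $2n$ bits. For the DFT, Tropp \cite{Tro08} bounded $\|\UOT\|$ without identifying its limit. Kunisky \cite{Kun23} gave a trace criterion for convergence of the largest eigenvalue when one density is $1/2$. He listed as open the limits of both extremal eigenvalues for Fourier and Paley frames, and the fluctuations of the largest one in any such model other than the Jacobi ensemble.

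Several ingredients of our proofs come from earlier work. The product of two centered projections is used to control the spectrum in \cite{Kun23} and in Yang's work on subspace embeddings \cite{Yan26}. The reverse characteristic polynomial is used to study a spectral radius in \cite{BCG22}. Letting a random matrix act on polynomials of low degree in its random variables is the method of equivalent operators of \cite{BKNPW26}; see also the references there. Our rigidity proof reveals the random variables one at a time. It belongs to the family of dynamical proofs of local laws, such as \cite{vSW19} and the Bernoulli flow of \cite{HK26}. Matrix concentration for resolvents with diagonal randomness appears in \cite{BDH25}, and the squared resolvent entries are followed along a Brownian flow of the potential in \cite{And26}.

\subsection{Notation}

We write $\circ$ for the entrywise product, $e_j$ for the coordinate vectors, $\one$ for the vector of ones, and $J=\one\one^T$. The norm $\|\cdot\|$ is the Euclidean or the operator norm. Let $P$ and $Q$ be the diagonal projections onto $\Omega$ and $T$, and put $\Pi=UQU^*$. Then $\UOT\UOT^*$ and $P\Pi P$ have the same nonzero eigenvalues.

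\begin{definition}
Let $P$ and $\Pi$ be orthogonal projections on $\C^n$ of ranks $n_1$ and $n_2$. Among the $\min(n_1,n_2)$ largest eigenvalues of $P\Pi P$, a total of $(n_1+n_2-n)_+$ equal $1$ for reasons of dimension. The remaining ones, $\lambda_1\ge\dots\ge\lambda_h$ with $h=\min(n_1,n_2,n-n_1,n-n_2)$, are called \emph{nontrivial}.
\end{definition}

Throughout, $\alpha,\beta\in[\tau,1-\tau]$ for a fixed $\tau>0$, and $0<\eps<1/10$ is fixed. Constants $c,C$, and those implicit in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $\tau$ and $\eps$. We put $L=(\log n)^4$, and write $a\prec b$ or $a=O_\prec(b)$ for $|a|\le L^Cb$. An event has \emph{overwhelming probability} if, for every $D$, it fails with probability at most $n^{-D}$ for all large $n$, uniformly in the other parameters.

\begin{note}\label{cond}
A binomial variable with $N$ trials and integer mean equals its mean with probability at least $1/(N+1)$. Hence an event that has overwhelming probability under independent sampling keeps this property when the size of the sample is prescribed to be its mean.
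\end{note}

\begin{note}\label{freed}
We use the matrix Freedman inequality \cite[Corollary 1.3]{Tro11}. Let $Z_j$ be $d_1\times d_2$ martingale differences with $\|Z_j\|\le b$. Let $\Sigma$ be the larger of the norms of $\sum_j\E_{j-1}Z_jZ_j^*$ and $\sum_j\E_{j-1}Z_j^*Z_j$. Then
\[
\P\Big(\Big\|\sum_jZ_j\Big\|\ge t,\ \Sigma\le v\Big)\le(d_1+d_2)\exp\Big(-\frac{t^2/2}{v+bt/3}\Big).
\]
We always take $t=(\log n)^2(\sqrt v+b)$. The \emph{mean} of an increment $Z$ is its expectation given the past. Its \emph{second moment} is the larger of the norms of the means of $ZZ^*$ and $Z^*Z$; centering does not increase it.
\end{note}

\section{Products of Centered Projections}

Our main object is the product of the two matrices
\[
X=\frac{P-\alpha}{\sqrt{\alpha(1-\alpha)}},\qquad S=\frac{\Pi-\beta}{\sqrt{\beta(1-\beta)}} .
\]
The eigenvalues of $X$ are $x_+=\sqrt{(1-\alpha)/\alpha}$ and $x_-=-1/x_+$, so $X^2=I+c_\alpha X$ with $c_\alpha=x_++x_-$. Define $s_\pm$ and $c_\beta$ from $S$ in the same way. Put
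\[
f(z)=\det(I-zXS),\qquad x(z)=r_0+r_1(z+1/z),\qquad \varpi=\sum_{j=1}^h\delta_{\lambda_j}-n\nu,
\]
where $r_0=\alpha+\beta-2\alpha\beta$ and $r_1=\sqrt{\alpha\beta(1-\alpha)(1-\beta)}$. Note that $r_\pm=r_0\pm2r_1$.

In this section we relate $f$ to the nontrivial eigenvalues and then bound the spectral radius of $XS$, in Proposition~\ref{radius}.

\begin{lemma}\label{two}
\begin{enumerate}
\item[(i)] If $x(z)=\lambda_j$ for some $j$, then $f(z)=0$.
\item[(ii)] Suppose $n_1=\alpha n$ and $n_2=\beta n$. For nonreal $z$ with $|z|<1$,
\[
\log f(z)=\int\log(x(z)-\lambda)\,d\varpi(\lambda).
\]
The logarithm on the right is principal, and the one on the left is the branch on each half disc that tends to $0$ at $z=0$.
\item[(iii)] If $n_1/n\to\alpha$, $n_2/n\to\beta$, and $\frac1n\Tr(XS)^j\to0$ for every $j\ge1$, then $\varpi/n\to0$ weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\C^n$ is an orthogonal sum of subspaces of dimension one or two that are invariant under $P$ and $\Pi$ \cite{Hal69}. Pair the one-dimensional subspaces on which $(P,\Pi)=(1,1)$ with those on which it is $(0,0)$, as far as possible. Do the same for $(1,0)$ and $(0,1)$. This leaves $h$ planes, on which both projections have rank one and $\Tr P\Pi=\lambda_j$. On such a plane $XS$ has determinant $1$ and trace $(\lambda_j-r_0)/r_1$. Therefore
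\begin{equation}\label{factor}
f(z)=(1-z\chi_1)^{|n_1+n_2-n|}(1-z\chi_0)^{|n_1-n_2|}\prod_{j=1}^h\frac z{r_1}\,(x(z)-\lambda_j).
\end{equation}
Here $\chi_1=x_+s_+$ if $n_1+n_2\ge n$ and $\chi_1=x_-s_-$ otherwise, while $\chi_0=x_+s_-$ if $n_1\ge n_2$ and $\chi_0=x_-s_+$ otherwise. This proves (i).

Under the hypothesis of (ii) we have $|\chi_0|,|\chi_1|\le1$, $x(\chi_0)=0$ and $x(\chi_1)=1$. Substitute $\lambda=r_0+2r_1\cos\varphi$, and use $r_+r_-=(\alpha-\beta)^2$ and $(1-r_+)(1-r_-)=(\alpha+\beta-1)^2$. For $0<\varphi<\pi$ this gives
\[
2\pi\frac{d\nu}{d\varphi}=1-\frac{(\alpha+\beta-1)^2}{1-\lambda}-\frac{(\alpha-\beta)^2}{\lambda}
=1-|\alpha+\beta-1|\,\mathcal P_{\chi_1}(\varphi)-|\alpha-\beta|\,\mathcal P_{\chi_0}(\varphi),
\]
where $\mathcal P_\chi(\varphi)=(1-\chi^2)/(1-2\chi\cos\varphi+\chi^2)$ is the Poisson kernel. Hence $\nu$ has mass $h/n$, and for $|z|<1$
\begin{equation}\label{poisson}
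\int\log\Big(\frac z{r_1}(x(z)-\lambda)\Big)d\nu=-|\alpha+\beta-1|\log(1-z\chi_1)-|\alpha-\beta|\log(1-z\chi_0),
\end{equation}
with logarithms vanishing at $z=0$. Since $\varpi$ has mass zero, \eqref{factor} and \eqref{poisson} give (ii).

For (iii), compare the Taylor coefficients of the logarithm of \eqref{factor} with those of \eqref{poisson}. The $j$th coefficient of $\log f$ is $-\Tr(XS)^j/j$, and that of the integrand in \eqref{poisson} is a polynomial in $\lambda$ of degree exactly $j$. So every moment of $\varpi/n$ tends to zero.
\end{proof}

We next bound products of deterministic and random matrices by products of $2\times2$ matrices. Let $\zeta_1,\dots,\zeta_N$ be independent variables, each with finitely many values. A \emph{random diagonal} matrix $D$ is one whose $i$th diagonal entry $D_i$ is a function of $\zeta_i$. Fix an integer $k\geq 1$. To such a $D$, and to a deterministic $N\times N$ matrix $A$, we attach
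\[
[D]=\begin{pmatrix}b_0&b_1\\b_1&b_2\end{pmatrix},\qquad [A]=\begin{pmatrix}a_0&a_1\\a_1&a_2\end{pmatrix}.
\]
Here $b_0,b_1,b_2$ are any upper bounds for all $|D_i|$, $(\E|D_i|^2)^{1/2}$ and $|\E D_i|$ respectively. Likewise $a_0\ge k\max|A_{ij}|$ and $a_2\ge\|A\|$, and $a_1$ bounds the norm of every submatrix formed by at most $k$ full rows or at most $k$ full columns of $A$.

\begin{lemma}\label{lowdeg}
Let $G=G_1\cdots G_l$ be a product of deterministic matrices and at most $j$ random diagonal matrices, and let $[G]=[G_1]\cdots[G_l]$. If $s\geq1$ is an integer and $2sj\le k$, then
\[
\E\Tr(G^*G)^s\le N\|[G]\|^{2s},\qquad \|\E G\|\le[G]_{22}.
\]
\end{lemma}

\begin{proof}
Let all matrices act by multiplication on the $L^2$ space of $\C^N$-valued functions of $\zeta$. This space is the orthogonal sum of its Hoeffding components $\mathcal H_B$, $B\subset\{1,\dots,N\}$. The component $\mathcal H_B$ consists of the functions of $(\zeta_i)_{i\in B}$ that have mean zero in each of these variables. Let $\mathcal H_{\le k}$ be the sum of the components with $|B|\le k$.

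Let $\E_i$ denote the average over $\zeta_i$, and define an orthogonal projection by $(\cK\psi)_i=\psi_i-\E_i\psi_i$. On $\mathcal H_B$ it acts as the coordinate projection onto $B$. A deterministic matrix preserves each $\mathcal H_B$. So on $\mathcal H_{\le k}$ the four blocks of $A$ with respect to $(\cK,\cK^\perp)$ have norms bounded by the entries of $[A]$.

The function $(\cK^\perp\psi)_i$ does not depend on $\zeta_i$. Hence $\|D\cK^\perp\|\le b_1$, $\|\cK^\perp D\|\le b_1$ and $\|\cK^\perp D\cK^\perp\|\le b_2$. Thus $[D]$ bounds the blocks of $D$, and also those of its compression to $\mathcal H_{\le k}$. It follows that $[G]$ bounds the blocks of the product $\widehat G$ of the compressed factors, and $\|\widehat G\|\le\|[G]\|$.

A random diagonal matrix maps $\mathcal H_{\le t}$ into $\mathcal H_{\le t+1}$. Therefore $(G^*G)^su=(\widehat G^*\widehat G)^su$ and $Gu=\widehat Gu$ for every constant vector $u$. Summing over $u=e_i$ gives the first claim. The second holds because constant vectors lie in the range of $\cK^\perp$.
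\end{proof}

Suppose now that $b_0\le C$, $b_1\le1$, $b_2=0$, $a_0\le1\le a_2$ and $a_1\le2$. Then $[D][A]$ has diagonal entries at most $a_1b_1+Ca_0$, upper right entry at most $Ca_2$, and lower left entry at most $a_0$. Consequently, entrywise,
\begin{equation}\label{power}
([D][A])^j\le\begin{pmatrix}r^j&Ca_2\,jr^{j-1}\\a_0\,jr^{j-1}&r^j\end{pmatrix}
\qquad\text{for every } r\ge a_1b_1+C\sqrt{a_0a_2}.
\end{equation}

\begin{proposition}\label{radius}
Let $D$ be a random diagonal matrix whose entries have mean $0$ and variance $1$ and are $O(1)$. Let $A$ be a deterministic Hermitian $N\times N$ matrix with $A^2=I+aA$, $a=O(1)$, and with entries of modulus at most $\mu$. For $0<t\le1$, the spectral radius of $DA$ is at least $1+t$ with probability at most
\[
CNt^{-2}\exp(-ct^3/\mu).
\]
If $\mu\to0$ as $N\to\infty$, then $\frac1N\Tr(DA)^j\to0$ almost surely for every $j\ge1$.
\end{proposition}

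\begin{proof}
We may take $a_0=k\mu$, $a_1^2=1+|a|k\mu$ and $a_2=O(1)$. Let $j=\lfloor ct^2/\mu\rfloor$ and $k=2j$; if $j=0$ the bound is trivial. For small $c$ we may use $r=1+t/3$ in \eqref{power}. By Lemma~\ref{lowdeg} with $s=1$ and Markov's inequality, the probability is at most
\[
CNj^2\Big(\frac{1+t/3}{1+t}\Big)^{2j}\le CNt^{-2}e^{-jt/3}.
\]
For the second claim fix $j$ and take $k=2j$. Since $b_2=0$, \eqref{power} shows that $[(DA)^{j-1}D]_{22}\le C_j\mu$. Hence $\|\E(DA)^j\|\le C_j\mu$. Changing one entry of $D$ changes $\Tr(DA)^j$ by at most $C_j$. The bounded differences inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\section{Revealing the Rows One at a Time}

In this section we bound $\log f(z)$ very close to the unit circle. The result is Proposition~\ref{local}, which we reach through a series of lemmas.

\begin{definition}
A projection $\Pi$ of rank $\beta n$ is \emph{flat} if
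\[
\max_{j,k}|S_{jk}|\le L/\sqrt n\qquad\text{and}\qquad\|S\circ\bar S-J/n\|\le L/\sqrt n .
\]
\end{definition}

The Gram matrix of an equiangular tight frame of $n$ unit vectors in $\C^{\beta n}$, multiplied by $\beta$, is a flat projection. Indeed, in that case $S\circ\bar S=(J-I)/(n-1)$.

\begin{lemma}\label{flat}
If $U$ is a complex Hadamard matrix and $T$ is uniformly random of size $\beta n$, then $UQU^*$ is flat with overwhelming probability.
\end{lemma}

\begin{proof}
By Note~\ref{cond} it suffices to prove the two inequalities for independent sampling. Then $S=\sum_jy_ju_ju_j^*$, where the $u_j$ are the columns of $U$ and the $y_j$ are independent and bounded, with mean $0$ and variance $1$. Hoeffding's inequality bounds the entries of $S$.

With $v_{jl}=u_j\circ\bar u_l$ we have $S\circ\bar S=\sum_{j,l}y_jy_lv_{jl}v_{jl}^*$. The terms with $j=l$ sum to $(\sum_jy_j^2)J/n^2$, and Hoeffding's inequality applies again. The others form the martingale $\sum_jy_j\sum_{l<j}y_l(v_{jl}v_{jl}^*+v_{lj}v_{lj}^*)$. For fixed $j$, each of the families $(\sqrt n\,v_{jl})_l$ and $(\sqrt n\,v_{lj})_l$ is orthonormal. So the martingale differences have norm $O(1/n)$, and Note~\ref{freed} applies.
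\end{proof}

For the rest of this section $\Pi$ is a fixed flat projection and $\alpha n$ is an integer. Until Proposition~\ref{local}, the diagonal entries of $P$ are independent with mean $\alpha$. The diagonal entries $X_i$ of $X$ then have mean $0$ and variance $1$.

For $|z|<1$ put $\eta=1-|z|^2$ and $\theta=|1-z^2|$. We call $z$ \emph{admissible} if
\[
n\eta\theta^2\ge n^\eps,\qquad\text{and either $z$ is real or }|\sin\arg z|\ge\theta/4 .
\]
Fix an admissible $z$. We reveal the $X_i$ in a uniformly random order, with time $m$ running from $n$ down to $0$. Let $H_m$ denote both the set of the $m$ indices still hidden and the diagonal projection onto that set. Define
\[
R_m=\big(S^{-1}-zX(I-H_m)\big)^{-1},\qquad \sigma_m=\sum_{j\notin H_m}X_j,
\]
\[
V_m=R_m\circ\bar R_m,\qquad W_m=R_m\circ R_m^T .
\]
We often omit the subscript $m$. Note that $R_n=S$ and $R_0=S(I-zXS)^{-1}$. For real $z$ the matrix $R$ is Hermitian, and $V=W$.

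If $i\in H_m$ is the next index revealed, then
\begin{equation}\label{step}
R_{m-1}=R+\xi Re_ie_i^TR,\qquad \xi=\frac{zX_i}{1-zX_iR_{ii}} .
\end{equation}
Let $\Lambda=\max_{j,k}|R_{jk}|$. When $\Lambda$ is small we have $\xi=zX_i+O(\Lambda)$ and, given the past and $i$,
\begin{equation}\label{xi}
\E\xi=z^2R_{ii}+O(\Lambda^2),\qquad\E\xi^2=z^2+O(\Lambda),\qquad\E|\xi|^2=|z|^2+O(\Lambda).
\end{equation}

We will show that $V$ is close to $J/M$ and that $W$ is close to $J/\Mt$, where
\[
M_m=n-|z|^2(n-m),\qquad\Mt_m=n-z^2(n-m).
\]
We also put
\[
g_m=\frac m{M_m},\qquad\gt_m=\frac m{\Mt_m},\qquad\ell_m=m+n\theta,\qquad\Delta_m=\frac n{\ell_m\sqrt{M_m}},\qquad\gamma=n^{-\eps/4}.
\]
These satisfy
\begin{equation}\label{scales}
\max(m,n\eta)\le M\le|\Mt|\le\ell\lesssim|\Mt|,\qquad M^{-1/2}\lesssim\Delta_m\le\Delta_0\le n^{-\eps/2}.
\end{equation}
The sequences $M_m$, $g_m$ and $m/\ell_m$ are nondecreasing in $m$, and $\Delta_m$ is decreasing. We use these facts and $\sum_{m\le n}1/m\le2\log n$ without comment.

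\begin{lemma}\label{ward}
Let $z$ be nonreal with $|z|<1$, and let $Y$ be diagonal with entries in $[x_-,x_+]$. Then $G=(S^{-1}-zY)^{-1}$ exists. With $\omega_j=1+c_\alpha|z|Y_j-|z|^2Y_j^2>0$, it satisfies
\[
\sum_j\omega_j|G_{jk}|^2=1+O\Big(\frac{|G_{kk}|}{|\sin\arg z|}\Big),\qquad
\|\diag(\omega)^{1/2}G\diag(\omega)^{1/2}\|\lesssim\frac1{|\sin\arg z|}.
\]
The same holds for $G^T$.
\end{lemma}

\begin{proof}
Choose $w\in\C$ with $2\Re w=-c_\beta$ and $2\Re(\bar wz)=c_\alpha|z|$. Then $|w|\lesssim1/|\sin\arg z|$. Since $S^{-2}=I-c_\beta S^{-1}$, the matrix $S^{-1}-w$ is $\sqrt{1+|w|^2}$ times a unitary matrix. Moreover
\[
1+|w|^2-|zY_j-w|^2=\omega_j=(x_+-|z|Y_j)(|z|Y_j-x_-)>0,
\]
so $G$ exists. Multiplying the identity $(S^{-1}-w)G=I+(zY-w)G$ on the left by its adjoint gives
\[
G^*\diag(\omega)G=I+(zY-w)G+G^*(zY-w)^* .
\]
The diagonal entries give the first claim. Multiplying on both sides by $\diag(\omega)^{1/2}$ gives a quadratic inequality that implies the second. For $G^T$, replace $S$ by $S^T$.
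\end{proof}

For $Y=X(I-H)$ we have $\omega_j=1$ when $j\in H$. Otherwise $\omega_j=(1-|z|)(1+|z|X_j^2)\asymp\eta$. Using $X_j^2=1+c_\alpha X_j$, we find
\begin{equation}\label{sumomega}
\sum_j\omega_j=M+O(\eta|\sigma|).
\end{equation}

We measure the errors in $V$ and $W$ by
\[
\cE^W=\|\Gamma(W-J/\Mt)\Gamma^*\|,\qquad\cE^V=\|\Gamma(V-J/M)\Gamma^*\| .
\]
For $W$, and for $V$ when $z$ is real, we take $\Gamma=H$. For $V$ when $z$ is nonreal, $\Gamma$ is the $2n\times n$ matrix $\binom{H}{\sqrt\eta\,I}$, so that $\Gamma^*\Gamma\asymp\diag(\omega)$. In all cases, for $m\ge m_0$, the matrix $\Gamma_{m_0}$ is $\Gamma_m$ multiplied on the left by a projection that does not depend on $m$.

\begin{definition}
The time $m$ is \emph{good} if $R_m$ exists and the following hold.
\begin{enumerate}
\item[(G1)] $\Lambda\le L^6M^{-1/2}$.
\item[(G2)] $K:=\|HRH\|\le\bar K_m:=(n/M)\,L^{1+(40/\eps)\log_n(n/M)}$.
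\item[(G3)] $\cE^V,\cE^W\le\gamma$, and all entries of $RHR^*-gI$ and $R^*HR-gI$ have modulus at most $\gamma$.
\item[(G4)] $|\sigma|\le L\sqrt m$.
\end{enumerate}
\end{definition}

Time $n$ is good, by flatness and $S^2=I+c_\beta S$. At a good time, for every $j\in\{1,\dots,n\}$,
\begin{equation}\label{basic}
\sum_{i\in H}|R_{ji}|^2\le2,\qquad\sum_{i\in H}|R_{ij}|^2\le2,\qquad K\prec n/\ell,\qquad\Lambda K\prec\Delta_m .
\end{equation}
For real $z$ the bound on $K$ follows from (G2), because $\eta=\theta$. For nonreal $z$ it follows from (G2) when $m\ge n\theta$, and from Lemma~\ref{ward} when $m<n\theta$. For nonreal $z$ and the $2n\times n$ matrix $\Gamma$, Lemma~\ref{ward} also gives
\begin{equation}\label{basicV}
\|\Gamma Re_j\|\lesssim1,\qquad\|\Gamma R^Te_j\|\lesssim1,\qquad\Lambda\|\Gamma R\Gamma^*\|\lesssim\Lambda/\theta\prec\Delta_0 .
\end{equation}

\begin{note}
Each of the next four lemmas concerns a fixed time $m_0<n$. It asserts that, with overwhelming probability, \emph{if all times $m>m_0$ are good then the stated bound holds at time $m_0$}. In the proofs, the increment from $m$ to $m-1$ is multiplied by the indicator that the times $n,\dots,m$ are good. By a union bound, an estimate already proved may be used at all times $m\ge m_0$. The definition of a good time is invariant under transposition, so estimates for rows also hold for columns.
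\end{note}

\begin{lemma}\label{norm}
$K_{m_0}\le\bar K_{m_0}$.
\end{lemma}

\begin{proof}
We may assume $m_0\ge1$. Let $m$ be the largest time with $M_m\le n^{\eps/20}M_{m_0}$, and put $\rho=M_{m_0}/M_m$. Then $m>m_0$, $\rho\ge m_0/m$ and $\rho\ge n^{-\eps/20}$. Also $\rho\le n^{-\eps/40}$ unless $m=n$.

Condition on the past at the good time $m$. Regard $A=H_mR_mH_m$ and $D=zX(H_m-H_{m_0})$ as $m\times m$ matrices. If $DA$ has spectral radius less than $1$, then
\begin{equation}\label{neumann}
H_{m_0}R_{m_0}H_{m_0}=\sum_{j\ge0}H_{m_0}A(DA)^jH_{m_0}.
\end{equation}
By Note~\ref{cond} we may suppose that each index of $H_m$ is put in $H_{m_0}$ independently with probability $m_0/m$. Then $D$ and $H_{m_0}$ are random diagonal. With $k=\lceil n^{3\eps/20}\rceil$, (G3) allows us to take
\[
a_0=k\Lambda_m,\qquad a_1^2=g_m+k\gamma,\qquad a_2=1+K_m,\qquad b_1^2=|z|^2(1-m_0/m),\qquad b_2=0
\]
in $[A]$ and $[D]$. Now $b_1^2g_m=1-\rho$ and $k\gamma=o(\rho)$. By \eqref{basic}, $a_0a_2=O_\prec(k\Delta_0)=o(\rho^2)$. So \eqref{power} holds with $r=1-\rho/3$.

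We may take $[H_{m_0}]=vv^T$ with $v=(1,\sqrt\rho)^T$. Entrywise,
\[
v^T[A]\lesssim(\sqrt\rho,\ 1+\sqrt\rho\,a_2),\qquad\sum_{j\ge0}([D][A])^jv\lesssim(a_2\rho^{-3/2},\ \rho^{-1/2})^T .
\]
Hence $\sum_j\|[H_{m_0}A(DA)^jH_{m_0}]\|\lesssim a_2/\rho$.

Let $j_*=\lceil n^{\eps/10}\rceil$, and apply Lemma~\ref{lowdeg} with $s=\lceil(\log n)^2\rceil$ and Markov's inequality. With overwhelming probability, $\|G\|\le2\|[G]\|$ for all the products $G=(DA)^j$ and $G=H_{m_0}A(DA)^jH_{m_0}$ with $j\le j_*$. In particular, the norms $\|(DA)^j\|$ with $j<j_*$ are polynomially bounded, and $\|(DA)^{j_*}\|\le\exp(-n^{\eps/20}/4)$. So \eqref{neumann} converges, and its terms with $j\ge j_*$ contribute $o(1)$. We conclude that $K_{m_0}\lesssim(1+K_m)/\rho$.

If $m=n$, this is $O(n/M_{m_0})$. Otherwise it is $O(\bar K_m/\rho)=O(\bar K_{m_0}/L)$.
\end{proof}

\begin{lemma}\label{schur}
$\cE^W_{m_0}\prec\Delta_{m_0}$ and $\cE^V_{m_0}\prec\Delta_0$.
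\end{lemma}

\begin{proof}
For real $z$ only $W$ needs to be considered. We treat both matrices as $Y=R\circ R^\sharp$, where
\[
(R^\sharp,\xi^\sharp,\zeta,M^\sharp,\Delta^\sharp_m)=
\begin{cases}(R^T,\ \xi,\ z^2,\ \Mt,\ \Delta_m)&\text{for }W,\\(\bar R,\ \bar\xi,\ |z|^2,\ M,\ \Delta_0)&\text{for }V.\end{cases}
\]
Put $E=Y-J/M^\sharp$ and $\cE=\|\Gamma E\Gamma^*\|$. Let $D_i$ and $F_i$ be the diagonal matrices formed from the $i$th column and the $i$th row of $R$. Define $D_i^\sharp$ and $F_i^\sharp$ from $R^\sharp$ in the same way. By \eqref{step},
\begin{equation}\label{dY}
Y_{m-1}-Y=\xi D_iR^\sharp F_i+\xi^\sharp D_i^\sharp RF_i^\sharp+\xi\xi^\sharp Ye_ie_i^TY .
\end{equation}
We estimate these terms after multiplying by $\Gamma_m$ on the left and $\Gamma_m^*$ on the right. Diagonal matrices pass through $\Gamma_m$ (being repeated in the two blocks when $\Gamma_m$ is $2n\times n$). Write $K'=\|\Gamma R\Gamma^*\|=\|\Gamma R^\sharp\Gamma^*\|$. Then $\Lambda K'\prec\Delta_m^\sharp$ by \eqref{basic} and \eqref{basicV}.

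By \eqref{basic}, $\sum_{i\in H}D_iD_i^*\le2I$ and $\sum_{i\in H}F_i^*F_i\le2I$. By \eqref{xi} and the Cauchy--Schwarz inequality, the first term of \eqref{dY} therefore has mean of norm $O(\Lambda K'/m)$. Its second moment is $O(\Lambda^2K'^2/m)$, and its norm is $O(\Lambda^2K')$. The second term obeys the same bounds. The third has norm $O(\Lambda^2)$, because $\|\Gamma Ye_i\|$ and $\|\Gamma Y^Te_i\|$ are $O(\Lambda)$. Up to an error of norm $O(\Lambda^3)$, its mean is
\[
\frac\zeta mYHY=\frac{\zeta J}{(M^\sharp)^2}+\frac{\zeta(EHJ+JHE)}{mM^\sharp}+\frac\zeta mEHE .
\]
The first summand equals $J/M^\sharp_{m-1}-J/M_m^\sharp$ up to an error of norm $O(M^{-2})$.

Now sum over $m>m_0$, apply Note~\ref{freed}, and pass from $\Gamma_m$ to $\Gamma_{m_0}$. Since $\cE_n\le2L/\sqrt n$ and $\cE_m\le\gamma$ for $m>m_0$, we obtain
\begin{equation}\label{gron}
\cE_{m_0}\le O_\prec(\Delta^\sharp_{m_0})+\sum_{m>m_0}\Big(\frac{\|\Gamma_{m_0}\one\|\,\big(\|\Gamma_mE_mH_m\one\|+\|\Gamma_mE_m^TH_m\one\|\big)}{m|M_m^\sharp|}+\frac{\gamma\cE_m}m\Big).
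\end{equation}
The same inequality holds with $m_0$ replaced by any $m_1\ge m_0$.

\emph{The case $Y=W$.} We may assume $m_0\ge1$. Put $\Theta=\max_{m\ge m_0}\cE_m/\Delta_m$ and $\Theta'=L^C+2\gamma\Theta\log n$. Since $\|H_m\one\|=\sqrt m$, \eqref{gron} gives
\[
\frac{\cE_{m_1}}{\sqrt{m_1}}\le\frac{\Theta'\Delta_{m_1}}{\sqrt{m_1}}+\sum_{m>m_1}\frac2{|\Mt_m|}\,\frac{\cE_m}{\sqrt m}.
\]
We have $|\Mt_j|\ge j$ and $|\Mt_j|\gtrsim n\theta$. Hence $\prod_{m_1<j<m}(1+2/|\Mt_j|)\lesssim(\ell_m/\ell_{m_1})^2$, and the discrete Gr\"onwall inequality yields
\[
\cE_{m_1}\lesssim\Theta'\Delta_{m_1}+\Theta'\frac{\sqrt{m_1}}{\ell_{m_1}^2}\sum_{m>m_1}\frac{\ell_m\Delta_m}{\sqrt m}\lesssim\Theta'\Delta_{m_1}\log n .
\]
In the last step we used $\ell_m\Delta_m\le n/\sqrt m$ and $m_1\le M_{m_1}\le\ell_{m_1}$. Thus $\Theta\lesssim\Theta'\log n$, which implies $\Theta\prec1$.

\emph{The case $Y=V$, with $z$ nonreal.} By Lemma~\ref{ward}, \eqref{sumomega} and (G4), all entries of $E\omega$ and $E^T\omega$ are $O_\prec(\Delta_0)$. The vector $\omega-H\one$ has entries $O(\eta)$, so $\|\Gamma E(\omega-H\one)\|\lesssim\sqrt{n\eta}\,\cE$. We also have $\|\Gamma EH\one\|\le\sqrt m\,\cE$ and $\|\Gamma\one\|\lesssim\sqrt M$. Together these give
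\[
\|\Gamma EH\one\|\lesssim\min(\sqrt m,\sqrt{n\eta})\,\cE+O_\prec(\Delta_0\sqrt M),
\]
and the same bound holds for $E^T$. So \eqref{gron} becomes
\[
\cE_{m_1}\le O_\prec(\Delta_0)+C\sum_{m>m_1}\Big(\frac{\min(\sqrt m,\sqrt{n\eta})}{m\sqrt{M_m}}+\frac\gamma m\Big)\cE_m .
\]
The coefficients have a bounded sum, and Gr\"onwall's inequality gives $\cE_{m_0}\prec\Delta_0$.
\end{proof}

\begin{lemma}\label{gram}
At time $m_0$, all entries of $RHR^*-gI$ and $R^*HR-gI$ are $O_\prec(\Delta_0)$.
\end{lemma}

\begin{proof}
We may assume $m_0\ge1$. Let $B=RHR^*$. By \eqref{step}, the increment of $B_{jk}$ is
\[
\xi R_{ji}B_{ik}+\bar\xi B_{ji}\bar R_{ki}+\big(|\xi|^2B_{ii}-|1+\xi R_{ii}|^2\big)R_{ji}\bar R_{ki}.
\]
We have $\sum_{i\in H}|B_{ik}|^2\le2K^2$. So the first two terms have mean $O(\Lambda K/m)$, second moment $O(\Lambda^2K^2/m)$ and modulus $O(\Lambda)$. The third has modulus $O(\Lambda^2)$. In it we write $B_{ii}=g+((V-J/M)H\one)_i$, and note that
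\[
\sum_{i\in H}\big|((V-J/M)H\one)_iR_{ji}R_{ki}\big|\lesssim\cE^V\sqrt m\,\Lambda\prec\Delta_0
\]
by Lemma~\ref{schur}. Hence the mean of the third term is $(|z|^2/M-1/m)B_{jk}+O_\prec(\Delta_0/m)$.

Since $g_{m-1}/g_m=1+|z|^2/M-1/m+O(1/(mM))$, we get
\[
(B_{m-1})_{jk}=\frac{g_{m-1}}{g_m}(B_m)_{jk}+O_\prec(\Delta_0/m)+Z_m .
\]
Here the $Z_m$ are martingale differences of modulus $O_\prec(\Delta_0)$, and their second moments sum to $O_\prec(\Delta_0^2)$. Solve this recursion, using $g_{m_0}/g_{m-1}\le1$ and $B_n=I+c_\beta S$, and apply Note~\ref{freed}. The claim for $R^*HR$ follows by transposition.
\end{proof}

\begin{lemma}\label{entries}
$\Lambda_{m_0}\le L^6M_{m_0}^{-1/2}$.
\end{lemma}

\begin{proof}
We bound four quantities in turn, each time using Note~\ref{freed}. The first three are needed only at positive times, so for them we assume $m_0\geq1$.

\emph{Rows of $V$.} Fix $j$ and let $v=HV^Te_j$. Then $\|v\|_1\le2$ and $\|v\|\lesssim\Lambda$. For $k\in H_m$ the increment of $V_{jk}$ is
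\[
2\Re(\xi R_{ji}R_{ik}\bar R_{jk})+|\xi|^2V_{ji}V_{ik}.
\]
As a vector indexed by $k$, the first term has norm $O(\Lambda^2)$ and mean of norm $O(\Lambda^2K/m)$. By (G3) its second moment is at most
\[
\frac Cm\,v^TVv\le\frac Cm\Big(\frac4M+\gamma\|v\|^2\Big)\lesssim\frac1{mM}.
\]
The second term has norm $O(\Lambda^3)$. Its mean is nonnegative and entrywise at most $(C/m)v^TV$. After restriction to $H_{m_0}$, this mean has norm
\[
O\big((\sqrt{m_0}/M_m+\gamma\Lambda)/m\big)=O\big(M_{m_0}^{-1/2}/m\big).
\]
At time $n$ we have $\|v\|\le2L/\sqrt n$. Summing over $m>m_0$, and treating columns in the same way, we obtain at time $m_0$
\begin{equation}\label{rows}
\|HVe_j\|,\ \|HV^Te_j\|\le L^2M^{-1/2}\qquad\text{for all }j.
\end{equation}

\emph{The trace.} Let $t=\Tr(HR)$ and $E=W-J/\Mt$. Then
\[
t_{m-1}-t=-R_{ii}+\xi\big(\gt+(EH\one)_i-R_{ii}^2\big).
\]
Subtract the term $zX_i\gt$, which has mean zero. By \eqref{xi}, what remains has mean $(z^2/\Mt-1/m)t+O(\Lambda^2+\Lambda\cE^W)$. Its second moment is $O(\Lambda^2+(\cE^W)^2)$ and its modulus is $O(1)$. Moreover,
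\[
\gt_{m-1}/\gt_m=1+z^2/\Mt-1/m+O(1/(m|\Mt|)),\qquad\gt_m-\gt_{m-1}=O(1/m).
\]
By Lemma~\ref{schur}, the quantity $y_m=t_m-z\gt_m\sigma_m$ therefore satisfies
\[
y_{m-1}=\frac{\gt_{m-1}}{\gt_m}\,y_m+O_\prec\Big(\frac n{\ell_mm}\Big)+Z_m .
\]
Here the $Z_m$ are bounded martingale differences with second moment $O_\prec(n^2/(\ell_m^2m))$. We have $y_n=\Tr S=0$ and $|\gt_{m_0}/\gt_{m-1}|\lesssim1$. Hence $y_{m_0}\prec n/\ell_{m_0}\le\Delta_0\sqrt{M_{m_0}}$. Together with (G4), this shows that for all $m>m_0$
\begin{equation}\label{trace}
|t_m|\le2L\sqrt{M_m}.
\end{equation}

\emph{The diagonal.} Let $d=(R_{jj})_{j\in H}$, so that $\|d\|\prec1$ at good times by (G1). The increment of $R_{jj}$ is $\xi W_{ji}$. For $j\in H_m$ its mean is
\[
\frac{z^2}m\Big(\frac t\Mt+(Ed)_j\Big)+O(\Lambda^2/m).
\]
By \eqref{trace} and (G3), the restriction of this vector to $H_{m_0}$ has norm $O(L/m)$. The vector of increments has norm $O(\Lambda)$. By \eqref{rows} its second moment is $O(L^4/m)$. Since $\|d\|\le L$ at time $n$, we obtain at time $m_0$
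\begin{equation}\label{diagonal}
\|d\|\le L^3 .
\end{equation}

\emph{All entries.} The increment of $R_{jk}$ is $\xi R_{ji}R_{ik}$, which is $O(\Lambda^2)$. By \eqref{rows}, $\sum_{i\in H}|R_{ji}R_{ik}|^2\le L^4/M$. So the second moment is $O(L^4/(mM))$. By \eqref{xi}, \eqref{diagonal} and the Cauchy--Schwarz inequality, the mean is $O(L^5M^{-1/2}/m)$. Summing over $m>m_0$ and using $\Lambda_n\le L/\sqrt n$ gives $\Lambda_{m_0}\lesssim L^5M_{m_0}^{-1/2}\log n$.
\end{proof}

\begin{proposition}\label{local}
Let $\Pi$ be flat, let $P$ be a uniformly random diagonal projection of rank $\alpha n$, and let $z$ be admissible. With overwhelming probability, $S^{-1}-zX$ has an inverse of norm at most $n$. If $z$ is nonreal, then also $\log f(z)\prec1$.
\end{proposition}

\begin{proof}
Consider first independent sampling. If time $m$ is good, then $\Lambda_m=o(1)$, and $R_{m-1}$ exists by \eqref{step}. By Lemmas~\ref{norm}--\ref{entries}, with overwhelming probability the first time that is not good, if there is one, violates (G4). By Hoeffding's inequality, with overwhelming probability $|\sum_{j\in H_m}X_j|\le L\sqrt m$ for all $m$. On the event that $P$ has rank $\alpha n$ we have $\sum_jX_j=0$, so these inequalities are exactly (G4). Hence on that event, outside a set of negligible probability, all times are good. In particular $\|R_0\|\le n\Lambda_0\le n$.

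At each step, $\det(I-zX(I-H)S)$ is multiplied by $1-zX_iR_{ii}$. For nonreal $z$ it follows that
\[
\log f(z)=\sum_{m=1}^n\log(1-zX_iR_{ii}),
\]
with principal logarithms on the right. To check the branch, note that by Lemma~\ref{ward} the function $\det(I-zYS)$ does not vanish on the convex set where $z$ lies in an open half disc and the $Y_j$ lie in $[x_-,x_+]$. It thus has a continuous logarithm there that vanishes at $Y=0$ and tends to $0$ as $z\to0$. Now move the entries of $Y$ from $0$ to $X_i$ one at a time; each factor stays close to $1$.

The sum equals $-z\sum_mX_iR_{ii}+O(\sum_m\Lambda_m^2)$. The first term is a martingale, and $\sum_m\Lambda_m^2\prec\sum_m1/m\prec1$. So Note~\ref{freed} gives $\log f(z)\prec1$. Note~\ref{cond} completes the proof.
\end{proof}

\section{Extremal Eigenvalues and Rigidity}

\begin{theorem}\label{edge}
Let $p,q\in(0,1)$, and let $U$ be an $n\times n$ unitary matrix with entries of modulus at most $\mu$. Put each index in $\Omega$ with probability $1-q$ and in $T$ with probability $1-p$, all independently. For $0<\delta\le1$, the nontrivial eigenvalues of $\UOT\UOT^*$ satisfy
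\begin{equation}\label{tail}
\P\big(\lambda_j\notin[r_--\delta,r_++\delta]\text{ for some }j\big)\le Cn\,\delta^{-1}\exp(-c\,\delta^{3/2}/\mu),
\end{equation}
where $c,C>0$ depend only on $p$ and $q$. If $\mu\log n\to0$, then almost surely the empirical distribution of the $\min(|\Omega|,|T|)$ largest eigenvalues converges to $f_{p,q}$, and
\[
\lambda_1\to r_+,\qquad\lambda_h\to r_- .
\]
The same statements hold for $P\Pi P$, with $|T|$ replaced by the rank of $\Pi$, if $\Pi$ is any deterministic projection such that the entries of $\Pi-\beta I$ have modulus at most $\mu$.
\end{theorem}

\begin{theorem}\label{rigid}
Let $\alpha,\beta\in[\tau,1-\tau]$ with $\alpha n$ and $\beta n$ integers. Let $U$ be a complex Hadamard matrix, and let $\Omega$ and $T$ be independent and uniformly random of sizes $\alpha n$ and $\beta n$. For every $\eps>0$, the nontrivial eigenvalues of $\UOT\UOT^*$ have the following properties with overwhelming probability.
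\begin{enumerate}
\item[(a)] They all lie in $[r_--n^{-2/3+\eps},\,r_++n^{-2/3+\eps}]$.
\item[(b)] For every $x_0\in[\tau,1-\tau]$,
\[
\big|\#\{j:\lambda_j>x_0\}-n\,\nu((x_0,\infty))\big|\le n^\eps .
\]
\item[(c)] If $|\alpha+\beta-1|\ge\tau$, then $|\lambda_1-r_+|\le n^{-2/3+\eps}$. If $|\alpha-\beta|\ge\tau$, then $|\lambda_h-r_-|\le n^{-2/3+\eps}$. If both conditions hold, then (b) holds for all real $x_0$.
\end{enumerate}
The same statements hold for $P\Pi P$ if $\Pi$ is any deterministic flat projection of rank $\beta n$.
\end{theorem}

The hypothesis $\mu\log n\to0$ in Theorem~\ref{edge} cannot be weakened to $\mu\log n=O(1)$. Suppose $p+q>1$, so that $r_+<1$. Let $U$ be the direct sum of $\lceil(\alpha\beta)^{-2s}\rceil$ copies of the DFT of dimension $s^2$. Then $\mu=1/s\asymp1/\log n$. Each block fixes the indicator vector of the multiples of $s$, and the support of this vector lies in both $\Omega$ and $T$ with probability $(\alpha\beta)^s$. So $\lambda_1=1$ with probability tending to one as $s\to\infty$.

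The error in Theorem~\ref{rigid}(b) is optimal up to the factor $n^\eps$, because a counting function takes integer values. The scale $n^{-2/3}$ is the eigenvalue spacing at a soft edge, and it is the size of the fluctuations in the Haar case \cite{Col05,Joh08}.

We comment on uncertainty principles before giving the proofs. Tao \cite{Tao05} proved that for prime $n$ no nonzero vector is supported on $T$ and has its DFT supported on $\Omega$, provided $|\Omega|+|T|\le n$. Theorem~\ref{edge} gives a quantitative version for random sets in every dimension. If $p+q>1$ and $\delta>0$ is fixed, then with probability at least $1-e^{-c_\delta\sqrt n}$ for large $n$, every vector supported on $T$ has at most the fraction $r_++\delta$ of its energy on the frequencies in $\Omega$. The vector used above shows that the order $\sqrt n$ in the exponent is sharp when $n$ is a square and $r_++\delta<1$.

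Two questions are not settled here. At a hard edge, where $r_-=0$ or $r_+=1$, we prove convergence of the extremal eigenvalue but not its optimal rate. Also, when $|\Omega|$ and $|T|$ are prescribed one expects Tracy--Widom fluctuations at a soft edge. Theorem~\ref{rigid} bounds these fluctuations on the expected scale but does not identify their law. In the model of \cite{Far10}, where the sizes are random, the law is given by Corollary~\ref{clt}.

\begin{proof}[Proof of Theorem~\ref{edge}]
Suppose some $\lambda_j$ is at distance more than $\delta$ from $[r_-,r_+]$. Then the equation $x(1/y)=\lambda_j$ has a real solution with $|y|+1/|y|\ge2+\delta/r_1$ and $|y|>1$. Since $r_1\le1/4$, we have $|y|\ge1+2\sqrt\delta$. By Lemma~\ref{two}(i), $y$ is an eigenvalue of $XS$.

For deterministic $\Pi$, apply Proposition~\ref{radius} with $D=X$ and $A=S$, whose entries are $O(\mu)$. For $\Pi=UQU^*$, put $X'=(Q-\beta)/\sqrt{\beta(1-\beta)}$ and apply it with
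\[
D=\begin{pmatrix}X&0\\0&X'\end{pmatrix},\qquad A=\begin{pmatrix}0&U\\U^*&0\end{pmatrix}.
\]
Then $(DA)^2$ is the direct sum of $XS$ and $X'U^*XU$, and these two matrices have the same characteristic polynomial. In both cases the choice $t=\sqrt\delta/2$ gives \eqref{tail}.

Now let $\mu\log n\to0$. For each fixed $\delta$ the bound \eqref{tail} is summable in $n$. Proposition~\ref{radius} also gives $\frac1n\Tr(XS)^j\to0$ almost surely. The ranks of $P$ and $\Pi$ are almost surely $\alpha n+o(n)$ and $\beta n+o(n)$. So $\varpi/n\to0$ by Lemma~\ref{two}(iii), and this is the convergence to $f_{p,q}$. Since the support of $\nu$ is all of $[r_-,r_+]$, the limits of $\lambda_1$ and $\lambda_h$ follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Lemma~\ref{flat} we may condition on $T$ and assume that $\Pi$ is flat. Since $\eps$ is arbitrary, it suffices to prove each claim with a fixed multiple of $\eps$ in its place.

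(a) Every real $z$ with $|z|\le1-n^{-1/3+\eps}$ is admissible. Apply Proposition~\ref{local} on a net of such points with spacing $n^{-2}$. The bound on the inverse shows that $S^{-1}-zX$ is also invertible between the points of the net. So $f$ has no zero in this interval. By Lemma~\ref{two}(i), every $\lambda_j$ is within $Cn^{-2/3+2\eps}$ of $[r_-,r_+]$.

(b) Let $x_0\in[r_-,r_+]\cap[\tau,1-\tau]$, and let $\kappa$ be its distance to $\{r_-,r_+\}$. For $0<v\le1$, let $z$ be the point of the unit disc with $x(z)=x_0+iv$. Then $|z|\asymp1$. From $|\Re(z+1/z)|\le2$ we get $|\sin\arg z|\ge\eta/2$. Hence
\[
\theta\le\eta+2|\sin\arg z|\le4|\sin\arg z| .
\]
Also $|\Im z|\le\theta$, so $|\Im z|\asymp\theta$. The identities
\[
(x(z)-r_+)(x(z)-r_-)=r_1^2(z-1/z)^2,\qquad v=r_1\eta\,|\Im z|/|z|^2
\]
now give $\theta^2\asymp\kappa+v$ and $n\eta\theta^2\asymp nv\sqrt{\kappa+v}$.

Choose $v$ so that $nv\sqrt{\kappa+v}=n^{2\eps}$. Then the points corresponding to $x_0+iv$ and $x_0+2iv$ are admissible. Write $\Phi(x)=\int\log(x-\lambda)\,d\varpi(\lambda)$. By Proposition~\ref{local} and Lemma~\ref{two}(ii), $\Phi(x_0+iv)\prec1$ and $\Phi(x_0+2iv)\prec1$ with overwhelming probability.

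Put $u=(\lambda-x_0)/v$. We have $\arg(x_0+iv-\lambda)=\pi/2+\arctan u$, and therefore
\[
\big|2\arg(x_0+iv-\lambda)-\arg(x_0+2iv-\lambda)-\pi1_{\lambda>x_0}\big|\lesssim\frac1{1+u^2}\asymp\log\frac{|x_0+2iv-\lambda|}{|x_0+iv-\lambda|}.
\]
Integrate the left side against $|\varpi|\le\varpi+2n\nu$. This yields
\[
|\varpi((x_0,\infty))|\lesssim|\Phi(x_0+iv)|+|\Phi(x_0+2iv)|+n\int\frac{d\nu(\lambda)}{1+u^2}.
\]
On $[\tau/2,1-\tau/2]$ the density of $\nu$ is $O(\sqrt{\kappa+|\lambda-x_0|})$. Outside this interval the integrand is $O(v^2)$. So the last term is $O(nv\sqrt{\kappa+v})=O(n^{2\eps})$.

Apply this on a net of spacing $n^{-2}$ in $[r_-,r_+]\cap[\tau,1-\tau]$ that contains the endpoints. Monotonicity of the counting function and of $\nu((x_0,\infty))$ extends the bound to all $x_0\in[\tau,1-\tau]$. Here we use that $r_+\ge\tau$, that $r_-\le1-\tau$, and that $n\nu$ has mass $h$.

(c) We have $1-r_+\ge(\alpha+\beta-1)^2$ and $r_-\ge(\alpha-\beta)^2$. So under the respective hypothesis, (b) with $\tau^2/2$ in place of $\tau$ applies near the edge in question. The measure $n\nu$ gives mass at least $cn^{3\eps/2}$ to the points within $n^{-2/3+\eps}$ of that edge. By (b), some eigenvalue therefore exceeds $r_+-n^{-2/3+\eps}$, or is at most $r_-+n^{-2/3+\eps}$, respectively. Part (a) gives the opposite inequality. If both hypotheses hold, then $\varpi$ is supported in $[\tau^2/2,1-\tau^2/2]$ by (a), and the last claim follows.
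\end{proof}

We finish with the singular values in the model with independent sampling. Let $s_{\max}=\sqrt{\lambda_1}$ and $s_{\min}=\sqrt{\lambda_h}$. Thus $s_{\min}$ is the smallest singular value of $\UOT$, and $s_{\max}=\|\UOT\|$ when $|\Omega|+|T|\le n$.

\begin{corollary}\label{clt}
Let $U$ be a complex Hadamard matrix, for instance the DFT, and let $\Omega$ and $T$ be as in Theorem~\ref{edge}. Then, in distribution,
\begin{align*}
\sqrt n\,\big(s_{\max}-\sqrt{r_+}\big)&\to N\big(0,\tfrac12(1-r_+)\big)&&\text{if }p+q\ne1,\\
\sqrt n\,\big(s_{\min}-\sqrt{r_-}\big)&\to N\big(0,\tfrac12(1-r_-)\big)&&\text{if }p\ne q .
\end{align*}
When both conditions hold, the convergence is joint and the limits are independent.
\end{corollary}

\begin{proof}
Write $\alpha=\sin^2a$ and $\beta=\sin^2b$ with $a,b\in(0,\pi/2)$. Then $\sqrt{r_\pm}=|\sin(a\pm b)|$. Define $\hat a$ and $\hat b$ in the same way from $|\Omega|/n$ and $|T|/n$. By the central limit theorem, $\sqrt n(\hat a-a)$ and $\sqrt n(\hat b-b)$ converge to independent $N(0,\frac14)$ variables. Their sum and difference thus converge to independent $N(0,\frac12)$ variables.

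Given their sizes, $\Omega$ and $T$ are independent and uniform. By Theorem~\ref{rigid}(c), under the respective hypotheses and with probability tending to one,
\[
s_{\max}=\sin(\hat a+\hat b)+O(n^{-2/3+\eps}),\qquad s_{\min}=|\sin(\hat a-\hat b)|+O(n^{-2/3+\eps}).
\]
The errors are $o(n^{-1/2})$. A first order expansion and $\cos^2(a\pm b)=1-r_\pm$ give the result.
\end{proof}

\end{document}
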